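\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Sharp HLS inequalities beyond positive definiteness]{Sharp Hardy--Littlewood--Sobolev inequalities on Heisenberg groups beyond positive definiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frank and Lieb found the sharp constant and all optimizers in the Hardy--Littlewood--Sobolev inequality on the Heisenberg group. We extend their theorem to every nonabelian group of Iwasawa type and to the whole range $0<\lambda<Q$. The cases that were open, $\lambda<4$ over the quaternions and $\lambda<12$ over the octonions, are those in which the kernel is indefinite. The proof is a maximum principle in $\lambda$. It rests on a lower bound for the second derivative of the logarithm of the sharp constant in terms of the dimension of the manifold of optimizers. Sharp logarithmic inequalities follow. On the Heisenberg group itself we also extend the theorem to $\lambda\le-2$, where the inequality is reversed.
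\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the best constant in the Hardy--Littlewood--Sobolev (HLS) inequality
\begin{equation}\label{eq:hls}
\left|\iint_{\G\times\G}\frac{\overline{f(u)}\,g(v)}{|u^{-1}v|^{\lambda}}\,du\,dv\right|
\le D\,\|f\|_p\|g\|_p,\qquad 0<\lambda<Q,\quad p=\frac{2Q}{2Q-\lambda}.
\end{equation}
Here $\G$ is a group of Iwasawa type with homogeneous dimension $Q$. These groups are the punctured boundaries of the hyperbolic spaces of rank one, namely Euclidean space and the Heisenberg groups over the complex numbers, the quaternions and the octonions. They are the setting in which \eqref{eq:hls} is conformally invariant. That $D$ is finite goes back to Folland and Stein \cite{FoSt1,FoSt2}.

The Euclidean constant was computed by Lieb \cite{Li}. On the complex Heisenberg group, Jerison and Lee \cite{JeLe} treated $\lambda=Q-2$, and Branson, Fontana and Morpurgo \cite{BrFoMo} treated the logarithmic limit $\lambda\to0$. Frank and Lieb \cite{FrLi} then settled all $0<\lambda<Q$. They reduce the problem to $f=g$, test the second variation with the coordinate functions of the sphere, and show by a spectral computation that the resulting inequality can hold only for constants.

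Frank and Lieb suggested that their method should apply to other groups of Heisenberg type. The quaternionic case $\lambda=Q-2$ is due to Ivanov, Minchev and Vassilev \cite{IvMiVa}. Christ, Liu and Zhang \cite{ChLiZh1,ChLiZh2} carried the method of \cite{FrLi} over to the quaternionic groups for $\lambda\ge4$ and to the octonionic group for $\lambda\ge12$. Below these thresholds the kernel has eigenvalues of both signs. The reduction to $f=g$ is then lost, and the spectral inequality at the center of the argument is false. In that range they proved only that the expected function is a local optimizer, and they left the global problem open. Later work on groups of Heisenberg type \cite{Ya,WaYa,Yz} concerns Sobolev inequalities of order at most two, which correspond to $\lambda\ge Q-2$.

We solve this problem, and so obtain the sharp constant and all optimizers of \eqref{eq:hls} on \emph{every} group of Iwasawa type for \emph{every} $0<\lambda<Q$. Letting $\lambda\to0$ gives the sharp logarithmic HLS inequalities on the quaternionic and octonionic spheres.

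The proof treats the sharp constant as a function of $\lambda$. An unexpected optimizer would be less symmetric than the expected one, so its conformal orbit would have a larger dimension. A Bochner-type formula on this orbit shows that each dimension contributes a definite amount to the second derivative of the logarithm of the sharp constant. The total would exceed the second derivative of the logarithm of the conjectured constant. Since the two constants agree at $\lambda=0$ and at the threshold of Christ, Liu and Zhang, the maximum principle shows that they agree in between.

We use the familiar entropy formulation of such inequalities (see \cite{CaCo}), and the first identities in Subsection~\ref{sec:bochner} are Bartlett's identities from statistics. Turning an excess of symmetry directions into a gap is similar in spirit to the volume gap of Cheng, Li and Yau \cite{ChLiYa}. We have not found the Bochner formula, or the maximum principle based on it, in the literature.

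The kernel is also indefinite when $\lambda<0$. Then $p<1$ and the inequality is reversed. In Euclidean space its sharp form was found by Dou and Zhu \cite{DoZh}. On the complex Heisenberg group, Han and Zhang \cite{HaZh} proved the reversed inequality and the existence of optimizers, but obtained only bounds on the constant. We show that the formula of Frank and Lieb gives the sharp constant for all $\lambda\le-2$. In this range we also classify all positive solutions of the Euler--Lagrange system on the sphere. The tool here is McCann's displacement interpolation \cite{Mc}, applied along the cosets of a maximal abelian subgroup.

Two natural extensions are not proved here: the range $-2<\lambda<0$ of the reversed inequality, and \eqref{eq:hls} on groups of Heisenberg type that are not of Iwasawa type. The latter groups lack the conformal symmetries that we count.

\section{Main result}

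Let $\F$ be one of $\C$, $\mathbb H$, $\mathbb O$, and let $m=\dim\im\F\in\{1,3,7\}$. Let $n\ge1$, with $n=1$ if $\F=\mathbb O$. The group $\G$ is $\F^n\times\im\F$ with the product
$$
(z,t)(z',t')=(z+z',\,t+t'+2\im z\cdot\overline{z'}).
$$
It carries Lebesgue measure $du$, the dilations $\delta(z,t)=(\delta z,\delta^2t)$ and the norm $|(z,t)|=(|z|^4+|t|^2)^{1/4}$. Its homogeneous dimension is $Q=(m+1)n+2m$. We write $\Sph$ for the unit sphere of $\F^{n+1}$ and $|\Sph|$ for its area. For $\lambda<Q$ we put
$$
p=\frac{2Q}{2Q-\lambda},\qquad H(z,t)=\left((1+|z|^2)^2+|t|^2\right)^{-(2Q-\lambda)/4},
$$
and
\begin{equation}\label{eq:const}
E_\lambda=\frac{\Gamma\big(\frac{Q-m+1}2\big)\,\Gamma\big(\frac{Q-\lambda}2\big)}
{\Gamma\big(\frac{2Q-\lambda}4\big)\,\Gamma\big(\frac{2Q-\lambda}4-\frac{m-1}2\big)},
\qquad
D_\lambda=\left(2^{m-Q/2}|\Sph|\right)^{\lambda/Q}E_\lambda .
\end{equation}

\begin{theorem}\label{main}
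Let $0<\lambda<Q$. All $f,g\in L^p(\G)$ satisfy
$$
\left|\iint_{\G\times\G}\frac{\overline{f(u)}\,g(v)}{|u^{-1}v|^{\lambda}}\,du\,dv\right|\le D_\lambda\|f\|_p\|g\|_p .
$$
Nonzero $f,g$ give equality if and only if
\begin{equation}\label{eq:opt}
f(u)=c\,H(\delta(u_0^{-1}u)),\qquad g(u)=c'H(\delta(u_0^{-1}u))
\end{equation}
with $c,c'\in\C\setminus\{0\}$, $\delta>0$ and $u_0\in\G$.
\end{theorem}

For $2(m-1)\le\lambda<Q$ this is known, and we use it. The case $m=1$ is \cite[Theorem 2.1]{FrLi}, the case $m=3$ is \cite[Theorem 3.1]{ChLiZh1}, and the case $m=7$ is \cite[Theorem 2.1]{ChLiZh2}. The range $0<\lambda<2(m-1)$ is new.

We work mostly on $\Sph$, with the \emph{normalized} surface measure $d\zeta$. The Cayley transform turns $|u^{-1}v|^2$ into a kernel $\rho(\zeta,\eta)$, which equals $|1-\zeta\cdot\overline\eta|$ when $\F$ is associative. Let $\cG$ be the conformal group of $\Sph$, let $\cK\subset\cG$ be the subgroup of rotations, and let $J_\gamma$ be the Jacobian of $\gamma\in\cG$. Appendix~\ref{sec:equiv} lists the standard facts about these objects and shows that Theorem~\ref{main} is equivalent to the following statement.

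\begin{theorem}\label{mainsph}
Let $0<\lambda<Q$. All $f,g\in L^p(\Sph)$ satisfy
\begin{equation}\label{eq:mainsph}
\left|\iint_{\Sph\times\Sph}\frac{\overline{f(\zeta)}\,g(\eta)}{\rho(\zeta,\eta)^{\lambda/2}}\,d\zeta\,d\eta\right|\le E_\lambda\|f\|_p\|g\|_p .
\end{equation}
Nonzero $f,g$ give equality if and only if both are multiples of $J_\gamma^{1/p}$ for one and the same $\gamma\in\cG$.
\end{theorem}

We shall use the notation
$$
Ig(\zeta)=\int_\Sph\rho(\zeta,\eta)^{-\lambda/2}g(\eta)\,d\eta,\qquad
I[f,g]=\int_\Sph f\,Ig\,d\zeta,\qquad
f_\gamma=J_\gamma^{1/p}\,f\circ\gamma .
$$
Then $\|f_\gamma\|_p=\|f\|_p$ and $I[f_\gamma,g_\gamma]=I[f,g]$. We denote the stabilizer of $f$ by $\cG_f=\{\gamma\in\cG: f_\gamma=f\}$.

\subsection*{The limiting case}
For $m=1$ the next inequality is due to \cite{BrFoMo}. For $m=3$ and $m=7$ it is new.

\begin{corollary}\label{mainlog}
If $f,g\in L\log L(\Sph)$ are probability densities, then
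$$
\iint_{\Sph\times\Sph} f(\zeta)\log\frac1{\rho(\zeta,\eta)}\,g(\eta)\,d\zeta\,d\eta
\le\frac1Q\int_\Sph(f\log f+g\log g)\,d\zeta-\sum_{j=1}^{(m-1)/2}\frac1{Q-2j}.
$$
Equality holds for $f=g=J_\gamma$, $\gamma\in\cG$.
\end{corollary}

\subsection*{Negative exponents}
Our second result is about the complex Heisenberg group.

\begin{theorem}\label{mainrev}
Let $\F=\C$ and $\lambda\le-2$. All nonnegative $f,g\in L^p(\G)$ satisfy
$$
\iint_{\G\times\G}f(u)\,|u^{-1}v|^{-\lambda}g(v)\,du\,dv\ge
\left(\frac{\pi^{n+1}}{2^{n-1}n!}\right)^{\lambda/Q}\frac{n!\,\Gamma(\frac{Q-\lambda}2)}{\Gamma^2(\frac{2Q-\lambda}4)}\,\|f\|_p\|g\|_p .
$$
The constant equals $D_\lambda$, and nonzero $f,g$ give equality if and only if they have the form \eqref{eq:opt} with $c,c'>0$. Moreover, suppose that $f,g$ are positive continuous functions on $\Sph$ with
\begin{equation}\label{eq:system}
Ig=c_1f^{p-1},\qquad If=c_2\,g^{p-1}
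\end{equation}
for some constants $c_1,c_2$. Then both are multiples of $J_\gamma^{1/p}$ for one and the same $\gamma\in\cG$.
\end{theorem}

Theorems \ref{main} and \ref{mainsph} and Corollary \ref{mainlog} are proved in Section~\ref{sec:proofs}, and Theorem~\ref{mainrev} is proved in Section~\ref{sec:rev}.

\section{Existence of an optimizer}\label{sec:exist}

Let $C_\lambda$ be the best constant in \eqref{eq:mainsph}. By an \emph{optimizing pair} we mean nonnegative $f,g$ with $\|f\|_p=\|g\|_p=1$ and $I[f,g]=C_\lambda$. We cannot assume $f=g$, so we include an existence proof for the bilinear problem. It follows the concentration--compactness scheme of Lions \cite{Lio}.

\begin{lemma}\label{normal}
Let $p>0$, and let $f_j\ge0$ satisfy $\|f_j\|_p=1$. There are $\gamma_j\in\cG$ such that no subsequence of $(f_j)_{\gamma_j}^p\,d\zeta$ converges weakly to a point mass.
\end{lemma}

\begin{proof}
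Regard $f_j^p\,d\zeta$ as a measure $\mu_j$ on $\G$, and let $B(u,r)=\{v:|u^{-1}v|<r\}$. The function $\sup_u\mu_j(B(u,r))$ tends to $0$ as $r\to0$ and to $1$ as $r\to\infty$. After a dilation and a translation we therefore have
$$
\mu_j(B(0,2))>\tfrac12\ge\sup_u\mu_j(B(u,1)).
$$
The first inequality prevents concentration at the point at infinity, and the second prevents it at any other point.
\end{proof}

\begin{proposition}\label{exist}
For $0<\lambda<Q$ there is an optimizing pair.
\end{proposition}

\begin{proof}
Take a normalized maximizing sequence $f_j,g_j\ge0$ and apply the transformations of Lemma~\ref{normal} to both functions. Along a subsequence, $f_j\rightharpoonup f$ and $g_j\rightharpoonup g$ in $L^p$, and $\tau_j=\frac12(f_j^p+g_j^p)\,d\zeta$ converges weakly to a probability measure $\tau$. This measure is not a point mass, and $\tau\ge\frac12(f^p+g^p)\,d\zeta$.

Partition $\Sph$ into finitely many Borel sets $P_i$ with $\tau(\partial P_i)=0$, and let $P_i^\epsilon$ be their closed $\epsilon$-neighborhoods. The kernel is bounded on $\{|\zeta-\eta|>\epsilon\}$, so this part of $I[f_j,g_j]$ converges to a number that is at most $I[f,g]$. The remaining part is at most
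$$
C_\lambda\sum_i\|f_j\|_{L^p(P_i^\epsilon)}\|g_j\|_{L^p(P_i^\epsilon)}\le C_\lambda\sum_i\tau_j(P_i^\epsilon)^{2/p}.
$$
We let $j\to\infty$, then $\epsilon\to0$, and then let the mesh of the partition tend to zero. Since $2/p>1$, we obtain
$$
C_\lambda\le I[f,g]+C_\lambda\sum_{\zeta}\tau(\{\zeta\})^{2/p}\le C_\lambda\Big(\tau_0^{2/p}+\sum_\zeta\tau(\{\zeta\})^{2/p}\Big),
$$
where $\tau_0$ is the mass of the nonatomic part of $\tau$. The numbers $\tau_0$ and $\tau(\{\zeta\})$ add up to one, so one of them equals one. It must be $\tau_0$. Hence $I[f,g]\ge C_\lambda$, and $(f,g)$ is an optimizing pair.
\end{proof}

Every optimizing pair satisfies the Euler--Lagrange equations
\begin{equation}\label{eq:el}
Ig=C_\lambda f^{p-1},\qquad If=C_\lambda g^{p-1}.
\end{equation}

\begin{lemma}\label{smooth}
If $0<\lambda<Q-2$, the members of an optimizing pair are smooth and strictly positive.
\end{lemma}

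\begin{proof}
Since $\rho\le2$, equation \eqref{eq:el} bounds $f$ and $g$ from below by a positive constant.

For the upper bound we use the argument of Brezis and Kato \cite{BrKa}. Let $q=2Q/\lambda>2$ be the exponent dual to $p$. Put $h=f^{p-1}+g^{p-1}\in L^q$ and $W=h^{q-2}\in L^{q/(q-2)}$. Then $C_\lambda h=I(f+g)\le I(Wh)$, and therefore
$$
h\le Th+b_L,\qquad\text{where}\quad T\phi=C_\lambda^{-1}I(W1_{\{W>L\}}\phi)
$$
and $b_L$ is a constant. Fix $q\le r<\infty$. By the weak Young inequality, $I$ maps $L^s$ to $L^r$ when $1/s=1/r+1-2/q$. By H\"older's inequality, $T$ thus has norm at most $\frac12$ on both $L^q$ and $L^r$ once $L$ is large. Iteration gives $h\le\sum_{j\ge0}T^jb_L\in L^r$. So $f,g\in L^r$ for all finite $r$, and \eqref{eq:el} shows that they are bounded.

Finally, $\rho(\cdot,\eta)$ is Lipschitz, so $|\nabla_\zeta\rho^{-\lambda/2}|\le\mathrm{const}\,\rho^{-\lambda/2-1}$. This is integrable because $\lambda/2+1<Q/2$. Hence $I$ maps $L^\infty$ to $C^1$. It commutes with the transitive group $\cK$, so it also maps $C^j$ to $C^{j+1}$. Smoothness follows from \eqref{eq:el}.
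\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

We use the abbreviations
$$
\alpha=\frac\lambda4,\qquad N=\frac Q2,\qquad a=\frac{m-1}2,\qquad
\Phi(\alpha)=\log C_{4\alpha},\qquad\Phi_0(\alpha)=\log E_{4\alpha}.
$$
Thus $1/p=1-\alpha/N$. Constants are admissible in \eqref{eq:mainsph}, so $\Phi\ge\Phi_0$. Theorem~\ref{mainsph} is known for $\alpha\ge a$. It remains to treat $m\in\{3,7\}$ and $0<\alpha<a$. Here $\lambda<Q-2$, so Lemma~\ref{smooth} applies.

\subsection{Strategy of the proof}

\emph{Step 1.} We have
$$
\Phi(\alpha)=\sup_{\mu,\nu}\ \log\iint\mu(\zeta)^{1-\alpha/N}\,\nu(\eta)^{1-\alpha/N}\rho(\zeta,\eta)^{-2\alpha}\,d\zeta\,d\eta,
$$
where $\mu$ and $\nu$ range over probability densities. By H\"older's inequality $\Phi$ is convex on $[0,N/2)$. It is finite there, and $\Phi(0)=0=\Phi_0(0)$. Convexity and the bound $\Phi\ge\Phi_0$ give continuity at $0$. So $\Phi-\Phi_0$ is continuous and nonnegative on $[0,a]$. It vanishes at $0$, and it vanishes at $a$ by \cite{ChLiZh1,ChLiZh2}.

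\emph{Step 2.} The main point is the following strengthening of convexity. Write
$$
\underline D^2\Phi(\alpha)=\liminf_{\epsilon\to0}\ \epsilon^{-2}\big(\Phi(\alpha+\epsilon)+\Phi(\alpha-\epsilon)-2\Phi(\alpha)\big).
$$

\begin{theorem}\label{key}
Let $0<\lambda=4\alpha<Q-2$, let $(f,g)$ be an optimizing pair, and let $k=\dim\cG/\cG_f$. Then
$$
\underline D^2\Phi(\alpha)\ge\frac{k}{(N-\alpha)(N-2\alpha)}.
$$
\end{theorem}

We prove this in Subsections \ref{sec:bochner} and \ref{sec:keyproof}.

\emph{Step 3.} Call an optimizing pair \emph{standard} if $f=g=J_\gamma^{1/p}$ for some $\gamma$. By \eqref{eq:el}, a pair is standard as soon as $f=J_\gamma^{1/p}$. Lemma~\ref{stab} in Appendix~\ref{sec:stab} therefore shows that $k\ge Q+2$ for every nonstandard pair. In Subsection~\ref{sec:gamma} we verify that
\begin{equation}\label{eq:gamma}
(N-\alpha)(N-2\alpha)\,\Phi_0''(\alpha)<Q+2\qquad\text{for }0<\alpha\le a .
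\end{equation}
Consequently, for $0<\alpha<a$,
\begin{equation}\label{eq:dichotomy}
\underline D^2(\Phi-\Phi_0)(\alpha)>0\quad\text{if there is a nonstandard optimizing pair at }\alpha .
\end{equation}

\emph{Step 4.} Suppose that $\Phi-\Phi_0$ is positive somewhere in $(0,a)$. By Step 1 it has a positive maximum at some $\alpha_*\in(0,a)$. Proposition~\ref{exist} provides an optimizing pair at $\alpha_*$. This pair is nonstandard, because standard pairs give the value $E_\lambda<C_\lambda$. But \eqref{eq:dichotomy} cannot hold at a maximum. Hence $\Phi=\Phi_0$ on $[0,a]$, which proves \eqref{eq:mainsph}. Applying \eqref{eq:dichotomy} once more, we see that \emph{every} optimizing pair is standard.

If nonzero complex-valued $f,g$ give equality in \eqref{eq:mainsph}, then $(|f|,|g|)$ is an optimizing pair up to normalization, and $\overline{f(\zeta)}g(\eta)$ has constant phase. So $f$ and $g$ are multiples of the same $J_\gamma^{1/p}$. Conversely, such functions give equality by conformal invariance. This proves Theorems \ref{mainsph} and \ref{main}, subject to Theorem~\ref{key}, Lemma~\ref{stab} and \eqref{eq:gamma}.

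\subsection{A Bochner formula on the manifold of optimizers}\label{sec:bochner}

Let $(f,g)$ and $k$ be as in Theorem~\ref{key}. We identify measures with their densities and put
$$
\mu=f^p,\qquad\nu=g^p,\qquad\pi(\zeta,\eta)=C_\lambda^{-1}f(\zeta)\,\rho(\zeta,\eta)^{-2\alpha}g(\eta).
$$
Equation \eqref{eq:el} says that $\pi$ is a probability measure with marginals $\mu$ and $\nu$. Let $\phi,\chi$ be smooth real functions with $\int\phi\,d\mu=\int\chi\,d\nu=0$. Expanding \eqref{eq:mainsph}, with constant $C_\lambda$, at the pair $f(1+t\phi)$, $g(1+t\chi)$ to second order in $t$ gives
\begin{equation}\label{eq:secvar}
2\iint\phi(\zeta)\chi(\eta)\,d\pi\le(p-1)\left(\int\phi^2\,d\mu+\int\chi^2\,d\nu\right).
\end{equation}

Consider the linear map $X\mapsto\frac d{dt}\big|_{t=0}\log f_{\exp tX}$ on the Lie algebra of $\cG$. Its kernel is the Lie algebra of $\cG_f$, so its rank is $k$. For elements $X_1,\dots,X_k$ of the Lie algebra and $\theta\in\R^k$ we set
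$$
\gamma(\theta)=\exp\sum_i\theta_iX_i,\qquad A=p\log\frac{f_{\gamma(\theta)}}f,\qquad B=p\log\frac{g_{\gamma(\theta)}}g .
$$
These are smooth functions on $\R^k\times\Sph$. Subscripts $i,j,l$ on $A$, $B$, and on $\ell$ below, denote derivatives in $\theta$. We choose the $X_i$ so that
\begin{equation}\label{eq:on}
\int A_iA_j\,d\mu=\delta_{ij}\qquad\text{at }\theta=0 .
\end{equation}
The pair $(f_{\gamma(\theta)},g_{\gamma(\theta)})$ is again optimizing. Hence $\pi_\theta=e^{(A(\zeta)+B(\eta))/p}\pi$ is a probability measure with marginals $\mu_\theta=e^A\mu$ and $\nu_\theta=e^B\nu$.

It is convenient to combine the three measures into one. A function on the disjoint union $(\Sph\times\Sph)\sqcup\Sph\sqcup\Sph$ is a triple $h=(h_0,h_1,h_2)$, and triples are multiplied componentwise. Define a signed measure $M_\theta$ on this union by
$$
\int h\,dM_\theta=\iint h_0\,d\pi_\theta-\frac1p\int h_1\,d\mu_\theta-\frac1p\int h_2\,d\nu_\theta ,
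$$
and let $M=M_0$. Let $\mathcal E$ be the vector space of triples
$$
[\phi,\chi]=\left(\frac{\phi(\zeta)+\chi(\eta)}p,\ \phi,\ \chi\right)
$$
with smooth real $\phi,\chi$. With $\ell=[A,B]$ we have $M_\theta=e^\ell M$, and all $\theta$-derivatives of $\ell$ lie in $\mathcal E$. The marginal conditions become
\begin{equation}\label{eq:m0}
\int h\,dM_\theta=0\qquad\text{for all }h\in\mathcal E\text{ and all }\theta,
\end{equation}
and \eqref{eq:secvar} becomes
\begin{equation}\label{eq:neg}
\int[\phi,\chi]^2\,dM\le0\qquad\text{if }\int\phi\,d\mu=\int\chi\,d\nu=0 .
\end{equation}

\begin{proposition}\label{bochner}
Let $\Sigma=\sum_i(\ell_{ii}+\ell_i^2)$, evaluated at $\theta=0$. At $\theta=0$ we have $\int B_iB_j\,d\nu=\delta_{ij}$ and
\begin{equation}\label{eq:bochner}
\int\Sigma^2\,dM=2\sum_{i,j}\int\ell_{ij}^2\,dM\le\frac{4k(2-p)}{p^2}.
\end{equation}
\end{proposition}

\begin{proof}
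Differentiating \eqref{eq:m0} once and twice, with $h$ fixed, we find
\begin{align}
\int\ell_i\,h\,dM_\theta&=0,\label{eq:m1}\\
\int(\ell_{ij}+\ell_i\ell_j)\,h\,dM_\theta&=0.\label{eq:m2}
\end{align}
These hold for every $\theta$ and every $h\in\mathcal E$, so $h$ may now depend on $\theta$. By \eqref{eq:m1}, $\int\ell_l\ell_{ij}\,dM_\theta=0$. Hence \eqref{eq:m2} with $h=\ell_l$ gives
$$
\int\ell_i\ell_j\ell_l\,dM_\theta=0\qquad\text{for all }\theta .
$$
We take $l=j$, differentiate with respect to $\theta_i$ at $\theta=0$, and sum over $i$ and $j$. This yields
$$
\int\Sigma\,\sum_j\ell_j^2\,dM+2\sum_{i,j}\int\ell_i\ell_j\ell_{ij}\,dM=0 .
$$
By \eqref{eq:m2} we have $\int\Sigma\,\ell_{jj}\,dM=0$, so the first term equals $\int\Sigma^2\,dM$. Again by \eqref{eq:m2}, $\int\ell_i\ell_j\ell_{ij}\,dM=-\int\ell_{ij}^2\,dM$. This proves the identity in \eqref{eq:bochner}.

From now on $\theta=0$. Using $h=[A_j,0]$ and $h=[0,B_i]$ in \eqref{eq:m1}, we get
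$$
(p-1)\int A_iA_j\,d\mu=\iint A_j(\zeta)B_i(\eta)\,d\pi=(p-1)\int B_iB_j\,d\nu .
$$
Thus $\int B_iB_j\,d\nu=\delta_{ij}$ by \eqref{eq:on}. Differentiating $\int e^A\,d\mu=\int e^B\,d\nu=1$ twice now gives $\int A_{ij}\,d\mu=\int B_{ij}\,d\nu=-\delta_{ij}$. Therefore
$$
\ell_{ij}=h_{ij}-\delta_{ij}[1,1],
$$
where $h_{ij}=[A_{ij}+\delta_{ij},B_{ij}+\delta_{ij}]$ satisfies the hypothesis of \eqref{eq:neg}. Since $[1,1]=(2/p,1,1)$, we have $\int h_{ij}[1,1]\,dM=0$ and $\int[1,1]^2\,dM=4/p^2-2/p$. Hence $\int\ell_{ij}^2\,dM\le2\delta_{ij}(2-p)/p^2$, and we sum over $i$ and $j$.
\end{proof}

\subsection{Proof of Theorem \ref{key}}\label{sec:keyproof}

For a probability density $\omega$ on $\Sph\times\Sph$ with marginals $\omega_1,\omega_2$, define
\begin{align*}
\mathcal F_\beta(\omega)&=\iint\omega\,\log\frac{(\omega_1(\zeta)\,\omega_2(\eta))^{1-\beta/N}\rho^{-2\beta}}{\omega}\,d\zeta\,d\eta,\\
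\mathcal J(\omega)&=-\frac1N\iint\omega\,\log\big(\rho^Q\,\omega_1(\zeta)\,\omega_2(\eta)\big)\,d\zeta\,d\eta .
\end{align*}
Jensen's inequality and the formula for $\Phi$ in Step 1 give $\mathcal F_\beta(\omega)\le\Phi(\beta)$. Since $\mathcal F_\beta$ is affine in $\beta$ with slope $\mathcal J$,
\begin{equation}\label{eq:jensen}
\Phi(\alpha+\epsilon)\ge\mathcal F_\alpha(\omega)+\epsilon\mathcal J(\omega).
\end{equation}

Write $\Sigma=(\Sigma_0,\Sigma_1,\Sigma_2)$. The measures $\Sigma_0\pi$, $\Sigma_1\mu$, $\Sigma_2\nu$ are the Laplacians in $\theta$ of $\pi_\theta$, $\mu_\theta$, $\nu_\theta$ at $\theta=0$. They have total mass zero, and the last two are the marginals of the first. For small $|t|$, therefore,
$$
\omega^t=(1+t\Sigma_0)\,\pi
$$
is a probability density with marginals $(1+t\Sigma_1)\mu$ and $(1+t\Sigma_2)\nu$. Inserting the definition of $\pi$ and using Proposition~\ref{bochner}, we obtain
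\begin{equation}\label{eq:F}
\begin{split}
\mathcal F_\alpha(\omega^t)&=\Phi(\alpha)-\int(1+t\Sigma)\log(1+t\Sigma)\,dM\\
&\ge\Phi(\alpha)-\frac{2k(2-p)}{p^2}\,t^2+O(|t|^3).
\end{split}
\end{equation}

Next, by the covariance \eqref{eq:cov} of $\rho$, the quantity
$$
\mathcal J(\pi_\theta)=-2\iint\log\rho\,d\pi_\theta-\frac1N\int(\mu_\theta\log\mu_\theta+\nu_\theta\log\nu_\theta)\,d\zeta
$$
does not depend on $\theta$. Its Laplacian at $\theta=0$ is
$$
\frac d{dt}\Big|_{t=0}\mathcal J(\omega^t)-\frac1N\sum_i\left(\int A_i^2\,d\mu+\int B_i^2\,d\nu\right),
$$
so this expression vanishes. Each of the $2k$ integrals equals one, and hence
\begin{equation}\label{eq:J}
\mathcal J(\omega^t)=\mathcal J(\pi)+\frac{2k}N\,t+O(t^2).
\end{equation}

We insert \eqref{eq:F} and \eqref{eq:J} into \eqref{eq:jensen} and choose $t=\epsilon p^2/(2N(2-p))$. For small $\epsilon$ of either sign this gives
$$
\Phi(\alpha+\epsilon)\ge\Phi(\alpha)+\epsilon\mathcal J(\pi)+\frac{k\,p^2}{2N^2(2-p)}\,\epsilon^2+O(|\epsilon|^3).
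$$
Since $p=N/(N-\alpha)$, we have $N^2(2-p)/p^2=(N-\alpha)(N-2\alpha)$. Adding the inequalities for $\epsilon$ and $-\epsilon$ proves the theorem.
\qed

\subsection{Proof of inequality \eqref{eq:gamma}}\label{sec:gamma}

Put $x=N-2\alpha$ and $y=N-\alpha$, and let $\psi=(\log\Gamma)'$. By \eqref{eq:const},
$$
\Phi_0''(\alpha)=4\psi'(x)-\psi'(y)-\psi'(y-a).
$$
Either $a=1$ and $N\ge5$, or $a=3$ and $N=11$. In both cases $0<\alpha\le a$ implies
$$
x\ge a+2\qquad\text{and}\qquad 0<y-a\le x .
$$
The trapezoidal and midpoint rules, applied to $\psi'(s)=\sum_{j\ge0}(s+j)^{-2}$, give
$$
\frac1s+\frac1{2s^2}<\psi'(s)<\frac1{s-1/2}\qquad\text{for }s>\tfrac12 .
$$
Since $y\le x+a<2x-1$, the upper bound yields
$$
4xy\,\psi'(x)<4y+\frac{4y}{2x-1}<4y+4 .
$$
The lower bound and the inequality between the arithmetic and geometric means yield
\begin{align*}
xy\big(\psi'(y)+\psi'(y-a)\big)&>2x+\frac{ax}{y-a}+\frac12\left(\frac xy+\frac{xy}{(y-a)^2}\right)\\
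&\ge2x+\frac{(a+1)x}{y-a}\ \ge\ 2x+a+1 .
\end{align*}
As $4y-2x=Q$, we conclude that $xy\,\Phi_0''(\alpha)<Q+3-a\le Q+2$.
\qed

\subsection{Proof of the endpoint inequality}

To prove Corollary~\ref{mainlog}, take $\omega(\zeta,\eta)=f(\zeta)g(\eta)$. Then $\alpha\mathcal J(\omega)=\mathcal F_\alpha(\omega)\le\Phi(\alpha)=\Phi_0(\alpha)$. Dividing by $\alpha$ and letting $\alpha\to0$, we find
$$
\mathcal J(\omega)\le\Phi_0'(0)=\psi(N-a)-\psi(N)=-\sum_{j=1}^a\frac1{N-j}.
$$
After division by two this is the claimed inequality. By \eqref{eq:E}, $\Phi_0'(0)=-2\int\log\rho\,d\eta$, so equality holds for $f=g=1$. It then holds for $f=g=J_\gamma$ by the invariance of $\mathcal J$.
\qed

\section{The reversed inequality}\label{sec:rev}

In this section $\F=\C$ and $\lambda\le-2$, so that $0<p<1$. We identify $\im\C$ with $\R$. The correspondence of Appendix~\ref{sec:equiv} remains valid, so we may work on either $\G$ or $\Sph$.

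\subsection{Existence of an optimizer}

Existence is proved in \cite{HaZh}; we give a short argument based on Lemma~\ref{normal}. Let $f_j,g_j\ge0$ be a minimizing sequence for $I[f,g]$ with $\|f_j\|_p=\|g_j\|_p=1$, transformed as in that lemma. Since $f_j^p$ does not concentrate, there is an $\epsilon>0$ such that
$$
\int_{\{\rho(\cdot,\eta)\ge\epsilon\}}f_j^p\,d\zeta\ge\epsilon\qquad\text{for all }j\text{ and }\eta .
$$
By H\"older's inequality, $If_j\ge\epsilon^{|\lambda|/2+1/p}$. Hence $(g_j)$ is bounded in $L^1$. Then $(g_j^p)$ is bounded in $L^{1/p}$ and cannot concentrate either, so $(f_j)$ is bounded in $L^1$ as well.

Along a subsequence, $f_j^p\rightharpoonup f^p$ and $g_j^p\rightharpoonup g^p$ in $L^{1/p}$, whence $\|f\|_p=\|g\|_p=1$. We may also assume that $f_j\,d\zeta$ and $g_j\,d\zeta$ converge weakly as measures. By convexity, their limits dominate $f\,d\zeta$ and $g\,d\zeta$. The kernel is continuous and nonnegative, so $(f,g)$ is a minimizer.

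For any minimizer, the same lower bound shows that $f,g\in L^1$. So $If$ and $Ig$ are continuous and positive. Minimality forces equality in the reverse H\"older inequality for $\int f\,Ig$ and for $\int g\,If$. Thus $f$ and $g$ are positive, continuous, and solve \eqref{eq:system}. It therefore suffices to prove the last assertion of Theorem~\ref{mainrev}.

\subsection{A reflection symmetry}

The map $\iota(z,t)=(\overline z,-t)$ is an automorphism of $\G$ that preserves the norm.

\begin{proposition}\label{reflect}
Let $f,g$ be positive continuous solutions of \eqref{eq:system}, and let $F,G$ be the corresponding functions on $\G$. There is a $u_0\in\G$ such that $F(\iota(u_0u))=F(u)$ for all $u\in\G$.
\end{proposition}

\begin{proof}
The functions $F$ and $G$ are comparable to $H$, so they are integrable against $(1+|u|)^{|\lambda|}$. They satisfy the analogue of \eqref{eq:system} with kernel $|u^{-1}v|^{|\lambda|}$.

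\emph{Step 1. Convexity along fibers.} Write $z=x+iy$ and $u=(x,\xi)$ with $\xi=(y,t)\in\R^{n+1}$. Then $\iota(x,\xi)=(x,-\xi)$. For $v=(x',\xi')$ we have $u^{-1}v=(x'-x,\Lambda_{x,x'}(\xi,\xi'))$, where
$$
\Lambda_{x,x'}(\xi,\xi')=\big(y'-y,\ t'-t-2\,y\cdot x'+2\,x\cdot y'\big)
$$
is \emph{linear} in $(\xi,\xi')$. For $x\ne0$, the function
$$
\xi\mapsto|(x,\xi)|^2=\sqrt{(|x|^2+|y|^2)^2+t^2}
$$
is smooth and strictly convex. Indeed, along a segment on which $y$ varies this follows from the strict convexity of $|y|^2$ and the convexity and monotonicity of the Euclidean norm. For fixed $y$ it is clear. Since $|\lambda|\ge2$, the function $\xi\mapsto|(x,\xi)|^{|\lambda|}$ is also smooth and strictly convex.

\emph{Step 2. Interpolation between $F$ and $F\circ\iota$.} For $x\in\R^n$ and $r>0$, let $\Omega_{x,r}=\{\xi:F(x,\xi)>r\}$. This is a bounded open set. Let $P_{x,r}$ be the optimal transport plan for the quadratic cost between Lebesgue measure on $\Omega_{x,r}$ and Lebesgue measure on $-\Omega_{x,r}$. It depends measurably on $(x,r)$ by \cite[Corollary 5.22]{Vi}. Define the finite measure
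$$
dP_F=dx\,dr\,dP_{x,r}(\xi_0,\xi_1),
$$
and put $\xi_s=(1-s)\xi_0+s\xi_1$ for $0\le s\le1$.

By McCann's theorem \cite{Mc}, the displacement interpolant between two densities bounded by one has density bounded by one. So the image of $P_F$ under the map to $(x,\xi_s,r)$ has a density $\sigma_s(u,r)\in[0,1]$, and $\sigma_0=1_{\{r<F(u)\}}$. Let $F_s=\int_0^\infty\sigma_s\,dr$. Then $F_0=F$ and $F_1=F\circ\iota$.

Since $p<1$, we have $(\sigma_s-\sigma_0)\,(F(u)^{p-1}-r^{p-1})\ge0$ pointwise. The interpolation does not change $r$, so
$$
\iint\sigma_s\,r^{p-1}\,du\,dr=\iint\sigma_0\,r^{p-1}\,du\,dr=\frac1p\int F^p\,du<\infty .
$$
Integrating the pointwise inequality therefore gives
\begin{equation}\label{eq:bathtub}
\int F_s\,F^{p-1}\,du\ge\int F^p\,du .
\end{equation}
We define $P_G$ and $G_s$ in the same way, using primed variables.

\emph{Step 3. The first variation.} For $s,s'\in[0,1]$ let
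\begin{align*}
\phi(s,s')&=\big|\big(x'-x,\ \Lambda_{x,x'}(\xi_s,\xi'_{s'})\big)\big|^{|\lambda|},\\
e(s,s')&=\iint\phi(s,s')\,dP_F\,dP_G=\iint F_s(u)\,|u^{-1}v|^{|\lambda|}G_{s'}(v)\,du\,dv .
\end{align*}
By Step 1, $\phi$ is convex and smooth in $(s,s')$ whenever $x\neq x'$, hence almost everywhere. The function $e$ is finite at the corners of the square, and so it is finite on the whole square.

The integral equations and \eqref{eq:bathtub} give $e(s,0)\ge e(0,0)$ and $e(0,s')\ge e(0,0)$. By monotone convergence of the difference quotients, $\partial_s\phi(0,0)$ and $\partial_{s'}\phi(0,0)$ are integrable and have nonnegative integrals. On the other hand, $e(1,1)=e(0,0)$, because $\iota$ preserves the kernel. It follows that the inequality
$$
\phi(1,1)\ge\phi(0,0)+\partial_s\phi(0,0)+\partial_{s'}\phi(0,0)
$$
is an equality almost everywhere. Strict convexity then implies
$$
\Lambda_{x,x'}(\xi_1-\xi_0,\ \xi_1'-\xi_0')=0\qquad P_F\otimes P_G\text{-almost everywhere}.
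$$

Write $\xi_1-\xi_0=(b,c)$ and $\xi_1'-\xi_0'=(b',c')$. The last identity says that $b=b'$ and $c-2x\cdot b=c'-2x'\cdot b'$. In each of these equations the two sides depend on different factors of the product measure, so both sides are constant. Call the constants $b_0$ and $c_0$. Then $(x,\xi_1)=u_0\,(x,\xi_0)$ with $u_0=(ib_0,c_0)\in\G$. Hence $F_1(u_0u)=F_0(u)$ almost everywhere, and by continuity everywhere.
\end{proof}

\subsection{Proof of Theorem \ref{mainrev}}

Let $f,g$ be positive continuous solutions of \eqref{eq:system}. The system is conformally invariant, so by Lemma~\ref{stab} we may assume that $\cG_f\subset\cK=U(n+1)$.

Let $R_\theta(z,t)=(e^{i\theta}z,t)$. We apply Proposition~\ref{reflect} to $(F,G)$ and to $(F\circ R_{\theta/2},G\circ R_{\theta/2})$, and compose the two symmetries of $F$ so obtained. This shows that $F$ is invariant under $u\mapsto R_\theta(u_1u)$ for some $u_1\in\G$. This map belongs to $\cG_f\subset U(n+1)$ and fixes the pole $(0,\dots,0,-1)$. It therefore also fixes the opposite pole, which is the origin of $\G$. So $u_1=0$, and $f$ is invariant under $\operatorname{diag}(e^{i\theta},\dots,e^{i\theta},1)$ for every $\theta$.

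The same reasoning applies to every rotation of $f$. Hence the Lie algebra of $\cG_f$ contains $i(1-P)$ for every orthogonal projection $P$ of rank one on $\C^{n+1}$. These elements span $\mathfrak u(n+1)$. Thus $f$ is constant, and by \eqref{eq:system} so is $g$.
\qed

\appendix

\section{Equivalence of Theorems \ref{main} and \ref{mainsph}}\label{sec:equiv}

The facts in the next two paragraphs are standard; see \cite{CoDoKoRi,AsCoDi}. For $u=(z,t)$ let $w(u)=1+|z|^2-t\in\F$. The Cayley transform
$$
\mathcal C(u)=\big(2w^{-1}z,\ 2w^{-1}-1\big)
$$
is a diffeomorphism of $\G$ onto $\Sph\setminus\{(0,\dots,0,-1)\}$, with Jacobian $2^{Q-m}|w|^{-Q}$. The function defined by
$$
\rho(\mathcal Cu,\mathcal Cv)=\frac{2\,|u^{-1}v|^2}{|w(u)|\,|w(v)|}
$$
extends continuously to $\Sph\times\Sph$ and vanishes only on the diagonal. For $\eta=(0,\dots,0,1)$ it equals $|1-\zeta_{n+1}|$.

The group $\cG$ is the connected isometry group of the hyperbolic space over $\F$ of real dimension $Q-m+1$. It acts smoothly on $\Sph$, it contains the left translations and the dilations of $\G$, and
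\begin{equation}\label{eq:cov}
\rho(\gamma\zeta,\gamma\eta)^Q=J_\gamma(\zeta)\,J_\gamma(\eta)\,\rho(\zeta,\eta)^Q .
\end{equation}
Its maximal compact subgroup $\cK$ is $U(n+1)$, $Sp(n+1)Sp(1)$ or $Spin(9)$, and it acts transitively on $\Sph$ by rotations. We have $\dim\cG/\cK=Q-m+1$, and every compact subgroup of $\cG$ is conjugate to a subgroup of $\cK$. Each $\gamma\in\cG$ can be written as a translation, followed by a dilation, followed by an element of $\cK$ (Iwasawa decomposition). It can also be written as a dilation composed on both sides with elements of $\cK$ (Cartan decomposition).

To a function $f$ on $\Sph$ we associate the function
$$
F=\big(2^{Q-m}|\Sph|^{-1}|w|^{-Q}\big)^{1/p}\,f\circ\mathcal C
$$
on $\G$. Then $\|F\|_p=\|f\|_p$, and for any two such pairs
$$
\iint\frac{\overline{F(u)}\,G(v)}{|u^{-1}v|^\lambda}\,du\,dv=\big(2^{m-Q/2}|\Sph|\big)^{\lambda/Q}\,I[\overline f,g].
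$$
Constants correspond to multiples of $H$. By the Iwasawa decomposition, the functions $J_\gamma^{1/p}$ correspond to the translates and dilates of $H$, up to constant factors.

It remains to evaluate $I[1,1]$. We use $\alpha$, $N$, $a$ from Section~\ref{sec:proofs}. The average of $|1-r\omega|^{-2\alpha}$ over unit $\omega\in\F$ is ${}_2F_1(\alpha,\alpha-a;a+1;r^2)$, and $\int_\Sph|\zeta_{n+1}|^{2j}\,d\zeta=(a+1)_j/(N-a)_j$. Gauss's summation formula thus gives, for all $\lambda<Q$,
\begin{equation}\label{eq:E}
\int_\Sph\rho(\zeta,\eta)^{-2\alpha}\,d\eta={}_2F_1(\alpha,\alpha-a;N-a;1)
=\frac{\Gamma(N-a)\,\Gamma(N-2\alpha)}{\Gamma(N-\alpha)\,\Gamma(N-a-\alpha)}=E_\lambda .
\end{equation}

\section{The stabilizer of a function}\label{sec:stab}

\begin{lemma}\label{stab}
Let $f$ be positive and continuous on $\Sph$. Then $\cG_{f_\gamma}\subset\cK$ for some $\gamma\in\cG$. If $m\in\{3,7\}$ and $f$ is not a multiple of any $J_\gamma^{1/p}$, then $\dim\cG/\cG_f\ge Q+2$.
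\end{lemma}

\begin{proof}
The closed subgroup $\cG_f$ preserves the measure $f^p\,d\zeta$. If a sequence in $\cG$ leaves every compact set, then by the Cartan decomposition a subsequence pushes this measure to a multiple of a point mass in the limit. Hence $\cG_f$ is compact, and so it is conjugate to a subgroup of $\cK$. This is the first assertion.

For the second we may assume that $\cG_f\subset\cK$ and that $f$ is not constant. Let $\cK_0\subset\cK$ be $Sp(n+1)$ if $m=3$ and $Spin(9)$ if $m=7$. This group is connected, has a simple Lie algebra, and is transitive on $\Sph$. Since $f$ is not constant, the homogeneous space $\cK_0/(\cK_0\cap\cG_f)$ has dimension $r\ge1$. The group $\cK_0$ acts on it with finite kernel, by isometries of an invariant Riemannian metric. Therefore $\dim\cK_0\le r(r+1)/2$.

Now $\dim Sp(n+1)\ge10$ and $\dim Spin(9)=36$, so $r\ge m+1$ in both cases. It follows that
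$$
\dim\cG/\cG_f=\dim\cG/\cK+\dim\cK/\cG_f\ge(Q-m+1)+(m+1)=Q+2 .\qedhere
$$
\end{proof}

\end{document}
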